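\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\fin}{\mathrm{fin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp large sieve inequality for symmetric-squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

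\begin{abstract}
We show that the large sieve norm of the symmetric-squares of Maass forms with spectral parameter in $[T,2T]$ is $(N+T^2N^{1/2})^{1+o(1)}$, for every length $N$. We also obtain new bounds for short windows and in the level aspect.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and motivation}
Let $q$ be square-free and let $1\le\Delta\le T$. For a Hecke--Maass newform $f$ of Laplace eigenvalue $1/4+t_f^2$, or a holomorphic newform $f$ of weight $2t_f$, on $\Gamma_0(q)$ with trivial character, write
\[
L(s,\sym^2f)=\sum_n\frac{\lambda_{\sym^2f}(n)}{n^s},
\qquad
\lambda_{\sym^2f}(n)=\sum_{\substack{d^2m=n\\(d,q)=1}}\lambda_f(m^2).
\]
Throughout, $\cF=\cF(q,\Delta,T)$ consists either of all the Maass newforms, or of all the holomorphic newforms, of level $q$ with $T\le t_f\le T+\Delta$. The large sieve problem for symmetric-squares asks for the size of
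\begin{equation}
\cB(\cF,N)=\max_{|{\bf a}|=1}\sum_{f\in\cF}\Big|\sum_{n\le N}a_n\lambda_{\sym^2f}(n)\Big|^2,
\end{equation}
where $|{\bf a}|$ is the $\ell^2$-norm. Harmonic weights are of size $(qT)^{o(1)}$, so we leave them out.

There have been two approaches, which we describe for Maass forms of level one. Using the Kuznetsov formula, Young \cite[Corollary 1.4]{Y} proved
\begin{equation}\label{eq:Young}
\cB(\cF,N)\ll(NT)^\eps\Big(\Delta TN^{1/2}+\Delta N+N(T+N)^{1/2}+\frac{N^2}{T}\Big).
\end{equation}
He also discovered that the coefficients are biased at squares of primes \cite[Proposition 1.6]{Y}. The bias accounts for the first term in \eqref{eq:Young}, and it rules out the ``optimistic'' bound $(|\cF|+N)^{1+\eps}$.

The other approach, due to Duke and Kowalski \cite{DK}, goes through duality and the $L$-functions $L(s,\sym^2f\times\sym^2f')$. In the present setting it gives
\begin{equation}\label{eq:DK}
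\cB(\cF,N)\ll(NT)^\eps\big(N+\Delta^{3/2}T^{5/2}N^{1/2}\big).
\end{equation}
The refinements of Thorner and Zaman \cite{TZ}, Jung and Lee \cite{JL}, and Pascadi and Thorner \cite{PT} give
\begin{equation}\label{eq:TZ}
\cB(\cF,N)\ll(NT)^\eps(N+\Delta^2T^4).
\end{equation}
For the full family $\Delta=T$, these estimates leave the size of $\cB(\cF,N)$ undetermined throughout $T^2<N<T^6$. At $N=T^4$, for example, the best of them is $T^{6+\eps}$.

\subsection{Statements of results}
Our main result settles the problem for the full family.

\begin{theorem}\label{thm:main}
Let $\cF=\cF(1,T,T)$, in either the Maass or the holomorphic case. Let $\eps>0$ and let $T$ be sufficiently large. Then for all $N\ge1$,
\begin{equation}
(NT)^{-\eps}\big(N+T^2N^{1/2}\big)\ll_\eps\cB(\cF,N)\ll_\eps(NT)^\eps\big(N+T^2N^{1/2}\big).
\end{equation}
\end{theorem}

The upper bound, $N+|\cF|N^{1/2}$, is what the method of \cite{DK} would give if the Lindel\"of hypothesis were known for all of the degree $9$ $L$-functions involved. The theorem also shows that the optimistic bound holds for $N\ge T^4$ and fails by a power for $T^\delta\le N\le T^{4-\delta}$.

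The upper bound is a case of a more general one. Let $r$ be the largest number of forms in $\cF$ that have the same symmetric fourth power lift.

\begin{theorem}\label{thm:general}
For $\cF=\cF(q,\Delta,T)$ and all $N\ge1$,
\begin{equation}\label{eq:general}
\cB(\cF,N)\ll_\eps(qTN)^\eps\Big(N+(qT)^{3/2}(\Delta+r)^{1/2}N^{1/2}\Big).
\end{equation}
For holomorphic forms $r\le1$, and for Maass forms of level one $r\ll T^{1+\eps}$.
\end{theorem}

When $r\ll\Delta$, this divides the second term of \eqref{eq:DK} by the size of the family. For holomorphic forms of fixed weight it reads
\begin{equation}\label{eq:level}
\cB(\cF,N)\ll(qN)^\eps\big(N+q^{3/2}N^{1/2}\big).
\end{equation}
This beats the trivial bound $qN$ for $N>q^{1+\delta}$ and is optimal for $N\ge q^3$. The corresponding ranges for the bound $N+q^4$ of \cite[Theorem 1.1]{PT} are $N>q^{3+\delta}$ and $N\ge q^4$.

\begin{coro}\label{coro:squares}
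The bound \eqref{eq:general} remains true with $\lambda_f(n^2)$ in place of $\lambda_{\sym^2f}(n)$. In particular, for Maass forms of level one,
\begin{equation}\label{eq:squares}
\sum_{T\le t_f\le2T}\Big|\sum_{n\le N}a_n\lambda_f(n^2)\Big|^2\ll(NT)^\eps\big(N+T^2N^{1/2}\big)|{\bf a}|^2.
\end{equation}
\end{coro}

The main theorem of \cite{Y} gives $N^2/T$ here when $N\ge T^2$, and \eqref{eq:squares} improves on it for all $N>T^{2+\delta}$. The level aspect of the corollary makes progress on \cite[Problem 7.29]{IK}.

\subsection{Sketch of proof}\label{sec:sketch}
Put
\begin{equation}
Q=q^3T^3\Delta,
\end{equation}
so that the Rankin--Selberg $L$-functions have conductor $O(Q^2)$. Let $\cP(N)$ be the large sieve norm formed from all the $GL_3$ coefficients $A_f(m,n)$ with $m^2n\le N$. The heart of the matter is to show $\cP(Q)\ll Q^{1+\eps}$. In this sketch we drop factors $Q^\eps$ and some lower-order terms. We use three relations, each for $Y\ge1$.

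The first comes from the functional equation:
\begin{equation}\label{eq:s1}
\cP(QY)\ll QY+Y\,\cP(Q/Y).
\end{equation}
The second puts Young's bias to use. Multiplication by squares of primes places about $Y^{1/2}$ copies of a sum of length $Q/Y$ inside a sum of length $Q$, so
\begin{equation}\label{eq:s2}
\cP(Q/Y)\ll Y^{-1/2}\cP(Q).
\end{equation}
These two are consistent with $\cP(N)=CN^{1/2}$ near $N=Q$, however large $C$ is. The third relation excludes this by forcing faster growth:
\begin{equation}\label{eq:s3}
\cP(Q)\ll Q+Y^{-2/3}\cP(QY).
\end{equation}
To prove \eqref{eq:s3}, we attach to an extremal vector a linear combination $\varphi$ of cusp forms on $GL_3$, and view $|\varphi|^2$ as a probability density on the space of lattices in $\R^3$. By unfolding, $\cP(N)/Q$ is then the expected number of primitive lattice points in a truncated cone of volume $N/Q$. One primitive point per lattice contributes the term $Q$. Each further point spans a plane with its neighbour, and so produces $Y^{2/3}$ lattice points when the volume is multiplied by $Y$.

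Together the three relations give
\[
\cP(Q)\ll QY^{1/3}+Y^{-1/6}\cP(Q),
\]
and it remains to take $Y$ to be a small power of $Q$.

Several ingredients come from earlier work. Completing the sum to the full Rankin--Selberg series by positivity is an idea of \cite{TZ}. A relation like \eqref{eq:s1} was proved by Young \cite[\S4]{Y3} for unit spectral boxes on $GL_3$, following Heath-Brown's recursive method for characters \cite{HB}. The proof of \eqref{eq:s2} adapts the monotonicity lemma of \cite{HB}. For characters of fixed order, de Faveri \cite{dF} recently obtained an optimal large sieve by a recursion for an enlarged norm. Bounding Fourier coefficients by unfolding and counting is classical on $GL_2$ \cite[Theorem 3.2]{Iw}, and our archimedean vectors are related to those of Jana and Nelson \cite{JN} and Nelson \cite{N}. The new points are \eqref{eq:s3} and its combination with the bias.

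\subsection{Remarks on possible improvements}
For $\Delta$ much smaller than $T$, and in the level aspect, we expect the true size to be $N+|\cF|N^{1/2}$. Our method reaches this only for $N\ge Q$. For Maass forms we have also not removed $r$, which is at most the largest multiplicity of a Laplace eigenvalue in $\cF$ and is presumably $1$. Finally, the coefficients $\lambda_f(n^2)$ have no known bias, so we do not claim that \eqref{eq:squares} is sharp for $N<T^4$.

\section{Preliminaries}
Implied constants may depend on $\eps$ and on the small fixed parameters $\delta$ and $\eta$ introduced below. We use the crude bound $|\cF|\ll Q$ freely.

\subsection{Symmetric powers}
Let $\pi_f=\sym^2f$ and $\Pi_f=\sym^4f$ be the lifts to $GL_3$ and $GL_5$ \cite{GJ,K}. They are self-dual, have trivial central character, and are unramified at $p\nmid q$. At $p\mid q$ the form $f$ is an unramified quadratic twist of the Steinberg representation, so $\pi_{f,p}$ is the Steinberg representation of $GL_3(\Q_p)$, whatever $f$ is.

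In view of these local components, a character that fixes $f$, $\sym^2f$ or $\sym^3f$ under twisting is unramified at every prime, hence trivial. So $\pi_f$ and $\Pi_f$ are cuspidal, by \cite{GJ} and \cite[Theorem 3.3.7]{KS}. For the same reason, distinct forms in $\cF$ are not twists of one another, so the $\pi_f$ are pairwise distinct by \cite[Theorem 4.1.2]{R}.

The Satake parameters of $\pi_f$ at $p\nmid q$ are $\beta,1,\beta^{-1}$, where by Kim and Sarnak \cite[Appendix 2]{K}
\begin{equation}\label{eq:KimSarnak}
|\beta|^{\pm1}\le p^{7/32}.
\end{equation}
The infinitesimal character of $\pi_{f,\infty}$ is $(\nu_f,0,-\nu_f)$, where $\nu_f=2it_f$ for Maass forms and $\nu_f=2t_f-1$ for holomorphic forms. In both cases $\nu_f^2$ is real, and
\begin{equation}\label{eq:nu}
|\nu_f|\le4T,\qquad\nu_f^2-\nu_{f'}^2\ll T\Delta\qquad(f,f'\in\cF).
\end{equation}

\begin{lemma}\label{lem:fibre}
If $f,f'\in\cF$ and $\Pi_f=\Pi_{f'}$, then $t_f=t_{f'}$. In the holomorphic case, $f=f'$.
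\end{lemma}

\begin{proof}
The first claim is read off from the archimedean component. For the second, let $\beta,\beta'$ be the parameters at $p\nmid q$, so that $\{\beta^{\pm1},\beta^{\pm2}\}=\{\beta'^{\pm1},\beta'^{\pm2}\}$. If $\beta'\ne\beta^{\pm1}$, then $\beta'=\beta^{\pm2}$ and $\beta=\beta'^{\pm2}$, so $\beta^{15}=1$. By the Sato--Tate theorem \cite{BLGHT}, such primes have density zero. With Deligne's bound we get
\[
\sum_p\big(\lambda_f(p^2)-\lambda_{f'}(p^2)\big)^2p^{-s}=o\Big(\log\frac1{s-1}\Big)\qquad(s\to1^+).
\]
If $\pi_f\ne\pi_{f'}$, Rankin--Selberg theory shows that this sum is $2\log\frac1{s-1}+O(1)$.
\end{proof}

Together with Weyl's law, this proves the assertions about $r$ in Theorem \ref{thm:general}.

We need a large sieve for the $\Pi_f$ only at very large lengths. By \cite[Theorem 1.1]{TZ} (see also \cite[Theorem 1.1]{PT}), there is an absolute constant $B$ such that
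\begin{equation}\label{eq:GL5}
\sum_\Pi\Big|\sum_{\substack{n\le X\\(n,q)=1}}a_n\lambda_\Pi(n)\Big|^2\ll(XQ)^\eps(X+Q^B)|{\bf a}|^2,
\end{equation}
where $\Pi$ runs over the \emph{distinct} representations among the $\Pi_f$.

\subsection{Rankin--Selberg $L$-functions}
Let $A_f(m,n)$ be the Hecke eigenvalues of $\pi_f$ when $(mn,q)=1$, and put $A_f(m,n)=0$ otherwise. They are real and multiplicative, and $A_f(1,n)=\lambda_{\sym^2f}(n)$ for $(n,q)=1$. The parameter of the tensor square of the Steinberg representation is the sum of the special parameters of dimensions $5$, $3$ and $1$. Its conductor is therefore $p^6$, its root number is $1$, and its $L$-factor is $L_p(s)=\prod_{j=0}^2(1-p^{-s-j})^{-1}$. Hence
\begin{equation}\label{eq:RS}
L(s,\pi_f\times\pi_{f'})=\sum_\ell\frac{\lambda_{f\times f'}(\ell)}{\ell^s}=Z(s)\sum_{m,n}\frac{A_f(m,n)A_{f'}(m,n)}{(m^2n)^s},
\end{equation}
where
\[
Z(s)=\sum_d\frac{\rho(d)}{d^s}=\prod_{p\nmid q}(1-p^{-3s})^{-1}\prod_{p\mid q}L_p(s).
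\]
We also write $Z(s)/\zeta(3s)=\sum_d\rho^*(d)d^{-s}$. Both $\rho$ and $\rho^*$ are nonnegative, $\rho(1)=\rho^*(1)=1$, and $Z(1/2)\ll q^\eps$.

The function \eqref{eq:RS} is entire, apart from a simple pole at $s=1$ when $f=f'$. Li's bound \cite[Theorem 2]{Li} gives the convexity bound for it in the critical strip. A contour shift to $\mathrm{Re}(s)=1-\eps$ then shows, for all $x>0$,
\begin{equation}\label{eq:Li}
\mathop{\mathrm{Res}}_{s=1}L(s,\pi_f\times\pi_f)\ll Q^\eps,\qquad\sum_{\ell\le x}\lambda_{f\times f}(\ell)\ll Q^\eps x.
\end{equation}

Put $u_f=|\nu_f|$. The functional equation is $L(1-s,\pi_f\times\pi_{f'})=\gamma_{f,f'}(s)L(s,\pi_f\times\pi_{f'})$, with
\begin{equation}\label{eq:gamma}
\gamma_{f,f'}(s)=q^{6s-3}\frac{\Gamma_\R(s)}{\Gamma_\R(1-s)}\,G_s(u_f)\,G_s(u_{f'})\,G_s(u_f+u_{f'})\,G_s(u_f-u_{f'}).
\end{equation}
Here, in the Maass and holomorphic cases respectively,
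\[
G_s(u)=\prod_\pm\frac{\Gamma_\R(s\pm iu)}{\Gamma_\R(1-s\pm iu)},\qquad G_s(u)=\frac{\Gamma_{\mathbb C}(s+|u|)}{\Gamma_{\mathbb C}(1-s+|u|)}.
\]
In the holomorphic case each of the four factors carries a root number $i^{2|u|+1}$, and their product is $1$.

\subsection{The norms}
Let $\cG$ be a nonempty subset of $\cF$. For ${\bf b}=(b_f)_{f\in\cG}$, put
\[
c_{\bf b}(m,n)=\sum_{f\in\cG}b_fA_f(m,n),\qquad\|{\bf b}\|_N^2=\sum_{m^2n\le N}|c_{\bf b}(m,n)|^2.
\]
Suppressing $\cG$ from the notation, define
\begin{equation}
\cP(N)=\max_{|{\bf b}|=1}\|{\bf b}\|_N^2,\qquad\Phi(N)=\max_{0<M\le N}\frac{\cP(M)}{M^{1/2}},\qquad\cR(N)=\sum_d\rho(d)\cP(N/d).
\end{equation}
All three are nondecreasing and vanish for $N<1$. By Cauchy's inequality and \eqref{eq:Li},
\begin{equation}\label{eq:trivial}
\cP(N)\le\cR(N)\ll|\cG|Q^\eps N,\qquad\cR(N)\ll Q^\eps N^{1/2}\Phi(N).
\end{equation}
If $n_0\mid q^\infty$ and $(n,q)=1$, then $\lambda_{\sym^2f}(n_0n)=n_0^{-1}A_f(1,n)$. So the duality principle gives
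\begin{equation}\label{eq:BP}
\cB(\cG,N)\le\zeta(2)\cP(N).
\end{equation}
For bounded $Q$, Theorem \ref{thm:general} and Propositions \ref{prop:FE} and \ref{prop:growth} below follow from \eqref{eq:trivial} and \eqref{eq:BP}. We therefore assume that $Q$ is large in terms of $\eps$, $\delta$ and $\eta$.

\section{Structural steps}
In this section we prove precise forms of \eqref{eq:s1}, \eqref{eq:s3} and \eqref{eq:s2}, in that order. The first two hold for every $\cG\subseteq\cF$.

\subsection{The functional equation}

\begin{lemma}\label{lem:separate}
For $\mathrm{Re}(s)=1/2$ there is a function $g_s$ with $\|g_s\|_1\ll|s|\log(2T)$ such that $G_s(u)=\int_\R g_s(\xi)e(u\xi)\,d\xi$ for $|u|\le8T$.
\end{lemma}

\begin{proof}
Let $s=1/2+i\tau$. The function $G_s$ is even and continuous, and $|G_s(u)|=1$. For $u>0$, the quantity $|G_s'(u)|$ equals
\[
\Big|\mathrm{Re}\,\frac{\Gamma'}{\Gamma}\Big(\frac14+i\frac{u+\tau}2\Big)-\mathrm{Re}\,\frac{\Gamma'}{\Gamma}\Big(\frac14+i\frac{u-\tau}2\Big)\Big|
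\qquad\text{or}\qquad
2\Big|\mathrm{Im}\,\frac{\Gamma'}{\Gamma}\Big(\frac12+u+i\tau\Big)\Big|
\]
in the two cases. By Stirling's formula both are $\ll|s|^2/(1+u)$. A smooth dyadic partition therefore writes $G_s$ on $[-8T,8T]$ as a sum of $O(\log2T)$ Lipschitz functions $h$, each satisfying $\|h\|_2^2\ll V$ and $\|h'\|_2^2\ll|s|^4/V$ for some $V\ge1$. Now use $\|\widehat h\|_1\ll\|h\|_2^{1/2}\|h'\|_2^{1/2}$.
\end{proof}

\begin{prop}\label{prop:FE}
For all $N\ge1$ we have $\Phi(N)\ll(NQ)^\eps\big(N^{1/2}+\Phi(Q)\big)$.
\end{prop}

\begin{proof}
Fix a smooth compactly supported $w\ge0$ on $[0,\infty)$ that equals $1$ on $[0,1]$. Its Mellin transform $\widetilde w$ decays rapidly in vertical strips, and its only singularity is a simple pole at $0$. For $|{\bf b}|=1$, positivity and \eqref{eq:RS} give
\[
\|{\bf b}\|_N^2\le\sum_{f,f'}b_f\overline{b_{f'}}\int_{(2)}\widetilde w(s)N^sL(s,\pi_f\times\pi_{f'})\frac{ds}{2\pi i}.
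\]
The factor $\gamma_{f,f'}(s)$ is holomorphic for $\mathrm{Re}(s)>0$. It vanishes at $s=1$, to order at least two if $f=f'$. Hence $L(0,\pi_f\times\pi_{f'})=0$. We move to $\mathrm{Re}(s)=-1$, crossing only the pole at $s=1$, and apply the functional equation:
\begin{equation}\label{eq:afterFE}
\|{\bf b}\|_N^2\ll Q^\eps N+\Big|\sum_{f,f'}b_f\overline{b_{f'}}\sum_\ell\lambda_{f\times f'}(\ell)\int_{(2)}\widetilde w(1-s)\gamma_{f,f'}(s)\frac{N^{1-s}}{\ell^s}\,ds\Big|.
\end{equation}
The integrand is holomorphic for $\sigma=\mathrm{Re}(s)\ge1/2$, where $\gamma_{f,f'}(s)\ll_\sigma|s|^{9\sigma}Q^{2\sigma-1}$. Moving far to the right shows that the terms with $\ell>L:=Q^2(NQ)^\delta/N$ contribute $O(1)$.

For the other terms we move to $\sigma=1/2$ and apply Lemma \ref{lem:separate} to $G_s(u_f\pm u_{f'})$. Every remaining factor of \eqref{eq:gamma} has modulus one and depends on at most one of $f,f'$. The contribution of these terms is therefore at most $O(N^{1/2}\log^22T)$ times the supremum, over unit vectors ${\bf b}',{\bf b}''$, of
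\[
\sum_{dm^2n\le L}\frac{\rho(d)\,|c_{{\bf b}'}(m,n)c_{{\bf b}''}(m,n)|}{(dm^2n)^{1/2}}\ll Z(1/2)\log(2+L)\,\Phi(L).
\]
If $N\ge N_0:=Q^{(1+\delta)/(1-\delta)}$, then $L\le Q$, and we conclude that
\[
\cP(N)\ll(NQ)^\delta\big(N+N^{1/2}\Phi(Q)\big).
\]
This bounds $\cP(M)/M^{1/2}$ for $M\ge N_0$. For $Q<M<N_0$ the ratio is at most $\cP(N_0)/Q^{1/2}$, and for $M\le Q$ it is at most $\Phi(Q)$. Taking $\delta$ small finishes the proof.
\end{proof}

\subsection{Unfolding}
Let $G=GL_3$ and let $U$ be its upper unipotent subgroup. Let $\psi$ be the standard character of $U(\Q)\backslash U(\A)$, which is unramified at every prime and equals $e(u_{12}+u_{23})$ at infinity. Write $e_3=(0,0,1)$. For $x\in\R^2$, let $\bar n(x)$ be the identity matrix with its last row replaced by $(x_1,x_2,1)$. Let $U_2$ be the upper unipotent subgroup of $GL_2(\R)$, let $dh$ be an invariant measure on $H=U_2\backslash GL_2(\R)$, and let $\|\cdot\|$ be the corresponding $L^2$-norm. Put
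\[
\Omega=\Big\{x\in\R^2:|x_1|\le\frac{Q^{-\delta}}{T^2},\ |x_2|\le\frac{Q^{-\delta}}{T\Delta}\Big\},\qquad S=\{h\in H:1\le|\det h|\le8\}.
\]
The next two lemmas supply our test vectors. They are proved in Section \ref{sec:vectors}.

\begin{lemma}[Archimedean vectors]\label{lem:arch}
There are a function $W_0$ of norm one supported on $S$, a real number $\theta$, and for each $f\in\cF$ a smooth $\psi$-Whittaker function $W_f$ of $\pi_{f,\infty}$, with the following properties. For $x\in\Omega$, the function $W_{f,x}(h)=W_f(\diag(h,1)\bar n(x))$ satisfies
\begin{equation}\label{eq:arch}
\|W_{f,x}\|=1,\qquad\|W_{f,x}-e^{i\theta x_2}W_0\|\le\tfrac12,\qquad\int_{H\smallsetminus S}|W_{f,x}(h)|^2\,dh\ll Q^{-10}.
\end{equation}
\end{lemma}

It is essential that $W_0$ and $\theta$ do not depend on $f$.

\begin{lemma}[Ramified vectors]\label{lem:Steinberg}
For $p\mid q$, the Steinberg representation of $G(\Q_p)$ has a Whittaker function $W_p$ such that, for $\mathrm{Re}(s)$ large,
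\begin{equation}\label{eq:Steinberg}
\int_{U(\Q_p)\backslash G(\Q_p)}|W_p(g)|^2\,{\bf 1}_{\Z_p^3}(e_3g)\,|\det g|^s\,dg=p^{3s}L_p(s).
\end{equation}
\end{lemma}

Let $\varphi_f\in\pi_f$ be the smooth cusp form whose Whittaker function is the product of $W_f$, the $W_p$ for $p\mid q$, and the normalized spherical functions for $p\nmid q$. Given ${\bf b}$, put $\varphi=\sum_{f\in\cG}b_f\varphi_f$.

Let $G^1=\{g\in G(\A):|\det g|=1\}$ and $\mathfrak X=G(\Q)\backslash G^1$. Each $g\in\mathfrak X$ determines a lattice of covolume one in $\R^3$, namely
\[
\Lambda_g=\{vg_\infty:v\in\Q^3,\ vg_\fin\in\widehat\Z^3\}.
\]
Let $n_g(Y)$ be the number of points, and $n_g^*(Y)$ the number of primitive points, of $\Lambda_g$ in the truncated cone
\[
\cC(Y)=\{z(x_1,x_2,1):x\in\Omega,\ 0<z\le Y^{1/3}/q\}.
\]
Define
\[
I(Y)=\int_{\mathfrak X}|\varphi(g)|^2n_g(Y)\,dg,\qquad I^*(Y)=\int_{\mathfrak X}|\varphi(g)|^2n^*_g(Y)\,dg.
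\]

\begin{lemma}\label{lem:unfold}
Let ${\bf b}(h,x)$ be the vector $(b_fW_{f,x}(h))_{f\in\cG}$. For a suitable absolute normalization of $dg$,
\begin{equation}\label{eq:unfold}
I(Y)=\int_\Omega\int_H\sum_d\rho(d)\,\|{\bf b}(h,x)\|^2_{Y|\det h|/d}\,\frac{dh}{|\det h|}\,dx.
\end{equation}
The same formula holds for $I^*(Y)$ with $\rho^*$ in place of $\rho$. Moreover,
\begin{equation}\label{eq:L2}
\int_{\mathfrak X}|\varphi(g)|^2\,dg\ll q^3Q^\eps|{\bf b}|^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $n_g(Y)=\sum_{0\ne v\in\Q^3}\Psi(vg)$, where $\Psi$ is the indicator function of $\cC(Y)\times\widehat\Z^3$. The Rankin--Selberg unfolding \cite[\S4]{JS} uses only cuspidality and Parseval's identity, so it applies to any nonnegative $\Psi$. If $W_\varphi$ is the Whittaker function of $\varphi$, it gives
\[
I(Y)=\int_{U(\A)\backslash G^1}|W_\varphi(g)|^2\,\Psi(e_3g)\,dg.
\]
The measure here is the product of those on $\R_{>0}U(\R)\backslash G(\R)$ and $U(\A_\fin)\backslash G(\A_\fin)$, with $g_\infty$ scaled so that $|\det g|=1$.

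Open the square and consider the pair $f,f'$. By the unramified computation \cite[\S2]{JS} and Lemma \ref{lem:Steinberg}, the integral over $g_\fin$ against $|\det g_\fin|^s$ equals $q^{3s}L(s,\pi_f\times\pi_{f'})$. Comparing coefficients, the set $|\det g_\fin|=q^3/\ell$ contributes $\lambda_{f\times f'}(\ell)$ for each integer $\ell\ge1$, and no other value of the determinant contributes.

At infinity we use the coordinates $g_\infty=z\,\diag(h,1)\bar n(x)$, in which the measure is $|\det h|^{-1}dh\,dx$. We have $e_3g_\infty=z(x_1,x_2,1)$ and $|z|^3|\det h|=\ell/q^3$. So $e_3g_\infty\in\cC(Y)$ exactly when $z>0$, $x\in\Omega$ and $\ell\le Y|\det h|$. With \eqref{eq:RS}, this proves \eqref{eq:unfold}. Restricting to primitive points replaces each $\Z_p^3$ by $\Z_p^3\smallsetminus p\Z_p^3$. This divides the Dirichlet series by $\zeta(3s)$, and so replaces $\rho$ by $\rho^*$.

The $\varphi_f$ are orthogonal, so it is enough to prove \eqref{eq:L2} for $\varphi=\varphi_f$. In that case \eqref{eq:unfold}, \eqref{eq:Li} and $\|W_{f,x}\|=1$ give $I(Y)\ll Q^\eps|\Omega|Y$ for every $Y$. For each $g$ we have $n_g(Y)\sim\mathrm{vol}\,\cC(Y)=|\Omega|Y/(3q^3)$ as $Y\to\infty$. Fatou's lemma now gives \eqref{eq:L2}.
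\end{proof}

\subsection{Lattice points in a cone}

\begin{lemma}\label{lem:lattice}
For all $g\in\mathfrak X$, $Y>0$ and integers $k\ge1$, we have $n_g^*(Y)\le1+k^{-2}n_g(8k^3Y)$.
\end{lemma}

\begin{proof}
Let $v_j=z_j(x^{(j)},1)$, $1\le j\le J$, be the primitive points in $\cC(Y)$. No two lie on the same ray, so the $x^{(j)}$ are distinct. Choose a linear form $\xi$ on $\R^2$, and an ordering, such that $\xi(x^{(1)})<\dots<\xi(x^{(J)})$.

For $j<J$ and integers $1\le a,b\le k$, write $av_j+bv_{j+1}=z(x,1)$. Then $z\le2kY^{1/3}/q$, and $x$ lies on the open segment joining $x^{(j)}$ and $x^{(j+1)}$. Since $\Omega$ is convex, the point lies in $\cC(8k^3Y)$. The value $\xi(x)$ determines $j$, and then linear independence determines $a$ and $b$. Hence $n_g(8k^3Y)\ge(J-1)k^2$.
\end{proof}

\begin{prop}\label{prop:growth}
For $1\le N\le Q$ and integers $1\le k\le Q$,
\[
\cP(N)\ll Q^\eps\big(Q+k^{-1/2}N^{1/2}\Phi(64k^3N)\big).
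\]
\end{prop}

\begin{proof}
Choose a unit vector ${\bf b}$ with $\|{\bf b}\|_N^2=\cP(N)$. Write ${\bf b}(h,x)=e^{i\theta x_2}W_0(h){\bf b}+{\bf e}(h,x)$. For $x\in\Omega$, \eqref{eq:arch} gives
\[
\int_S\|{\bf e}(h,x)\|_N^2\,dh\le\cP(N)\int_S|{\bf e}(h,x)|^2\,dh\le\tfrac14\cP(N).
\]
By Minkowski's inequality, $\int_S\|{\bf b}(h,x)\|_N^2\,dh\ge\frac14\cP(N)$. Keeping only $d=1$ and $h\in S$ in Lemma \ref{lem:unfold}, we find
\begin{equation}\label{eq:Ilower}
I^*(N)\ge\tfrac1{32}|\Omega|\cP(N).
\end{equation}

In the other direction, let $Y=8k^3N\le8Q^4$. By \eqref{eq:unfold},
\begin{equation}\label{eq:Iupper}
I(Y)\le\int_\Omega\int_H\frac{\cR(Y|\det h|)}{|\det h|}\,|{\bf b}(h,x)|^2\,dh\,dx\ll|\Omega|\big(\cR(8Y)+1\big).
\end{equation}
Here we treated $h\notin S$ with the first bound in \eqref{eq:trivial} and the last bound in \eqref{eq:arch}.

Lemma \ref{lem:lattice} and \eqref{eq:L2} give $I^*(N)\ll q^3Q^\eps+k^{-2}I(Y)$. Since $q^3/|\Omega|\asymp Q^{1+2\delta}$, \eqref{eq:Ilower} and \eqref{eq:Iupper} imply
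\[
\cP(N)\ll Q^{1+2\delta+\eps}+k^{-2}\cR(64k^3N).
\]
Now apply the second bound in \eqref{eq:trivial} and take $\delta$ small.
\end{proof}

\subsection{Amplification by squares}
The bias comes from the identity
\begin{equation}\label{eq:bias}
A_f(1,p^2)=A_f(1,p)^2-A_f(1,p)=1+\lambda_{\Pi_f}(p)\qquad(p\nmid q).
\end{equation}
We cannot show that $\lambda_{\Pi_f}(p)$ oscillates over small primes for every $f$, so we set aside the forms for which it might not.

Fix a small $\eta>0$. Let $\cK$ be the set of powers of $2$ in $[Q^\eta,Q^{1/\eta}]$. For $K\in\cK$, let $\cL_K$ be the set of primes $p\nmid q$ in $(K/2,K]$. An integer up to $Q$ has $O(1)$ prime factors in this interval, so in particular $|\cL_K|\asymp K/\log K$.

\begin{defi}
A form $f\in\cF$ is \emph{regular} if $\sum_{p\in\cL_K}A_f(1,p^2)\ge\frac12|\cL_K|$ for every $K\in\cK$. Otherwise it is \emph{irregular}.
\end{defi}

\begin{lemma}\label{lem:Linnik}
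The irregular forms have $O(Q^\eps)$ distinct lifts $\Pi_f$.
\end{lemma}

\begin{proof}
We follow Linnik's treatment of the least quadratic nonresidue. There are $O(\log Q)$ values of $K$, so fix one. Put $S_i=\sum_{p\in\cL_K}\lambda_\Pi(p)^i$. By \eqref{eq:bias}, it suffices to count the $\Pi$ with $|S_1|\ge\frac12|\cL_K|$.

Let $j=\lceil B/\eta\rceil$, and let $a_n$ be the indicator function of the products of $j$ distinct primes from $\cL_K$. By Newton's identities, $j!\sum_na_n\lambda_\Pi(n)$ equals $S_1^j$ plus a fixed linear combination of products $S_{i_1}\cdots S_{i_l}$ in which $i_1+\dots+i_l=j$ and some index is at least $2$. By \eqref{eq:KimSarnak}, for $i\ge2$ we have
\[
S_i\ll K^{1+7i/16}\le K^{15i/16}=o(|S_1|^i).
\]
Hence $|\sum_na_n\lambda_\Pi(n)|\gg|\cL_K|^j$. Applying \eqref{eq:GL5} with $X=K^j\ge Q^B$, the number of such $\Pi$ is $\ll Q^\eps(K/|\cL_K|)^j\ll Q^{2\eps}$.
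\end{proof}

\begin{prop}\label{prop:amplify}
If every form in $\cG$ is regular, then $\Phi(Q)\ll Q^{\eta-1/2}\cP(Q)$.
\end{prop}

\begin{proof}
We bound $\cP(M)/M^{1/2}$ for $1\le M\le Q$. If $M>\frac14Q^{1-2\eta}$, it is enough that $\cP(M)\le\cP(Q)$. Otherwise choose $K\in\cK$ with $Q/4<MK^2\le Q$, and write $\cL=\cL_K$.

Let ${\bf b}$ be a unit vector with $\|{\bf b}\|_M^2=\cP(M)$. Define
\[
b_f'=b_f\Big(\frac1{|\cL|}\sum_{p\in\cL}A_f(1,p^2)\Big)^{-1},\qquad b_f^{(p)}=b_f'A_f(1,p^2).
\]
Then ${\bf b}=|\cL|^{-1}\sum_p{\bf b}^{(p)}$. We have $|{\bf b}'|\le2$ by regularity, and $|{\bf b}^{(p)}|\ll K^{7/16}$ by \eqref{eq:KimSarnak}.

If $p\nmid mn$, multiplicativity gives $c_{{\bf b}^{(p)}}(m,n)=c_{{\bf b}'}(m,np^2)$. For $m^2n\le M$, only $O(1)$ primes of $\cL$ divide $mn$. Applying Cauchy's inequality separately to the two kinds of primes, we get
\[
|c_{\bf b}(m,n)|^2\ll\frac1{|\cL|}\sum_{p\in\cL}|c_{{\bf b}'}(m,np^2)|^2+\frac1{|\cL|^2}\sum_{p\in\cL}|c_{{\bf b}^{(p)}}(m,n)|^2.
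\]
Sum over $m^2n\le M$. Each pair $(m,np^2)$ occurs $O(1)$ times, so
\[
\cP(M)\ll\frac{\cP(Q)}{|\cL|}+\frac{K^{7/8}}{|\cL|}\cP(M).
\]
The last term can be absorbed on the left, which leaves $\cP(M)\ll(M/Q)^{1/2}(\log Q)\cP(Q)$.
\end{proof}

\section{Properties of the test vectors}\label{sec:vectors}

\subsection{Proof of Lemma \ref{lem:arch}}
We use two facts about the Whittaker model of a generic irreducible unitary representation of $GL_3(\R)$. First, the norm $\|W\|^2=\int_H|W(\diag(h,1))|^2\,dh$ is invariant under all of $GL_3(\R)$ \cite{Ba,JS}. Second, every smooth function on $GL_2(\R)$ that transforms by $\psi$ under $U_2$, and has compact support modulo $U_2$, is the restriction of a smooth Whittaker function \cite[Proposition 5]{J}. We will choose one such function $W_0$ and let $W_f$ be its extension in $\pi_{f,\infty}$.

\emph{The action of the Lie algebra.} We use the coordinates
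\[
h=\begin{pmatrix}y_1y_2&0\\y_2y_3&y_2\end{pmatrix},\qquad y_1,y_2\in\R^\times,\quad y_3\in\R,
\]
which cover a dense open subset of $H$. Put $D_i=y_i\,\partial/\partial y_i$ for $i=1,2$, and $\partial=\partial/\partial y_3$.

Let $W$ be any smooth Whittaker function of $\pi_{f,\infty}$. Let $L_{ij}$ and $R_{ij}$ denote left and right differentiation along the elementary matrix $E_{ij}$. With $\kappa=2\pi i$, we have $L_{12}W=L_{23}W=\kappa W$ and $L_{13}W=0$. On functions invariant under the centre, restricted to the matrices $\diag(h,1)$ above,
\[
L_{11}=D_1,\qquad L_{22}=D_2-D_1,\qquad L_{33}=-D_2,\qquad L_{21}=y_1\partial.
\]
There are bi-invariant differential operators whose top-order parts are $\sum_{i<j}(L_{ii}L_{jj}-L_{ji}L_{ij})$ and $\det(L_{ij})$. By the Harish-Chandra isomorphism, their eigenvalues are symmetric polynomials of degrees $2$ and $3$ evaluated at $(\nu_f,0,-\nu_f)$. They are thus of the form $-\nu_f^2+c_0$ and $c_1\nu_f^2+c_2$, where the $c_i$ denote absolute constants.

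Order each monomial in these operators so that the $L_{ij}$ with $i<j$ act first and the $L_{ii}$ act last. The lower-order terms have weight zero, so they are combinations of polynomials in the $L_{ii}$ and, for the cubic operator, of the products $L_{ji}L_{ij}$. On the matrices $\diag(h,1)$, the two eigenvalue equations therefore become
\begin{align}
\kappa L_{32}W&=\big[\nu_f^2-D_2^2+D_1D_2-D_1^2-\kappa y_1\partial+P_1\big]W,\label{eq:L32}\\
\kappa^2L_{31}W&=(\kappa D_1+c_3)L_{32}W+\big[c_1\nu_f^2+D_1D_2(D_2-D_1)-(\kappa D_2+c_4)y_1\partial+P_2\big]W,\label{eq:L31}
\end{align}
where $P_j$ is a fixed polynomial of degree at most $j$ in $D_1,D_2$. Conjugating $E_{3i}$ by $\diag(h,1)$ gives $\sum_j(h^{-1})_{ij}E_{3j}$, so
\begin{equation}\label{eq:R}
R_{31}W=\frac{L_{31}W}{y_1y_2},\qquad R_{32}W=\frac{L_{32}W}{y_2}-\frac{y_3L_{31}W}{y_1y_2}.
\end{equation}
Thus $R_{31}$ and $R_{32}$ act on the restriction of $W$ by differential operators in $y_1,y_2,y_3$. Since $W$ was arbitrary, these formulas may be iterated.

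\emph{The choice of $W_0$.} Let $\nu_0=\nu_{f_0}$ for one fixed $f_0\in\cF$, and define a real function $\phi$ on $[1,2]$ by
\[
y\phi'(y)=(17T^2y-\nu_0^2)^{1/2}.
\]
By \eqref{eq:nu} the radicand is $\asymp T^2$, so $\phi^{(j)}\ll_jT$ for $j\ge1$. Call a function \emph{admissible} if it has the form
\[
T^{1/2}e^{i\phi(y_2)}\,w(y_1,y_2,Ty_3),
\]
where $w$ is supported in $[1,2]^2\times[-1,1]$ and each derivative of $w$ is bounded uniformly in all parameters. An admissible function is supported on $S$ and has norm $O(1)$. Let $W_0$ be an admissible function of norm one, built from a constant multiple of a fixed bump function $w$.

Write $\mathcal O(X)$ for an operator that takes admissible functions to $X$ times admissible functions. Then
\[
y_1^{\pm1},\ y_2^{\pm1},\ D_1=\mathcal O(1),\qquad y_3=\mathcal O(T^{-1}),\qquad D_2,\ \partial=\mathcal O(T),
\]
and $D_2^2=\nu_0^2-17T^2y_2+\mathcal O(T)$. By \eqref{eq:L32} and \eqref{eq:nu},
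\[
\kappa L_{32}=17T^2y_2+\mathcal O(T\Delta).
\]
Then \eqref{eq:L31} gives $L_{31}=\mathcal O(T^2)$. Define the real number $\theta$ by $i\theta=17T^2/\kappa$. From \eqref{eq:R},
\begin{equation}\label{eq:Rsize}
R_{31}=\mathcal O(T^2),\qquad R_{32}-i\theta=\mathcal O(T\Delta).
\end{equation}

\emph{Conclusion.} For $x\in\Omega$, put $\mathcal D=x_1R_{31}+x_2(R_{32}-i\theta)$. By \eqref{eq:Rsize}, the restriction of $\mathcal D^jW_f$ is $Q^{-j\delta}$ times an admissible function. The operator $\mathcal D$ generates the unitary group $t\mapsto e^{-it\theta x_2}\pi_{f,\infty}(\bar n(tx))$. So $\|W_{f,x}\|=1$, and Taylor's formula gives, for each fixed $J\ge1$,
\[
\Big\|e^{-i\theta x_2}W_{f,x}-\sum_{j<J}\frac{\mathcal D^jW_f}{j!}\Big\|\le\frac{\|\mathcal D^JW_f\|}{J!}\ll_JQ^{-J\delta}.
\]
The case $J=1$ gives the second assertion in \eqref{eq:arch}. The sum over $j<J$ is supported on $S$, so any $J\ge5/\delta$ gives the third. \qed

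\subsection{Proof of Lemma \ref{lem:Steinberg}}
Let $W_p$ be a nonzero Iwahori-fixed vector, and call the integral in \eqref{eq:Steinberg} $J(s)$. Every $G(\Z_p)$-translate of $W_p$ is fixed by the principal congruence subgroup of level $p$. Therefore $W_p$ vanishes on $\diag(a_1,a_2,a_3)G(\Z_p)$ unless $|a_1/a_2|\le p$ and $|a_2/a_3|\le p$. The condition $e_3g\in\Z_p^3$ says $|a_3|\le1$. So the integrand is supported on $|\det g|\le p^3$.

By \cite[Theorem 2.7]{JPSS}, $J(s)/L_p(s)$ is a Laurent polynomial in $p^{-s}$. Hence $J(s)=p^{3s}L_p(s)F(p^{-s})$ for a polynomial $F$. The dual Whittaker function $g\mapsto W_p(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element, is fixed by the same congruence subgroup. Its integral therefore has the same shape, with a polynomial $\widetilde F$.

The function ${\bf 1}_{\Z_p^3}$ is its own Fourier transform, so the local functional equation \cite[Theorem 2.7]{JPSS} reads
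\[
p^{3(1-s)}\widetilde F(p^{s-1})=p^{6(1/2-s)}\,p^{3s}F(p^{-s}).
\]
Thus $\widetilde F(p^{s-1})=F(p^{-s})$, and $F$ is constant. The constant is positive, since $J(s)>0$ for large real $s$. Rescaling $W_p$ makes it $1$. \qed

\section{Completing the proof of Theorem \ref{thm:general}}
Insert Proposition \ref{prop:FE} into Proposition \ref{prop:growth}. For any $\cG\subseteq\cF$, any $1\le N\le Q$ and any integer $1\le k\le Q$, this gives
\[
\cP(N)\ll Q^\eta\big(Q+kN+k^{-1/2}N^{1/2}\Phi(Q)\big).
\]
With $k=\lceil Q^{6\eta}\rceil$ we obtain
\begin{equation}\label{eq:key}
\cP(N)\ll Q^{1+7\eta}+Q^{-2\eta}N^{1/2}\Phi(Q)\qquad(1\le N\le Q).
\end{equation}

First let $\cG$ be the set of regular forms. Take $N=Q$ in \eqref{eq:key} and apply Proposition \ref{prop:amplify}:
\[
\cP(Q)\ll Q^{1+7\eta}+Q^{-\eta}\cP(Q).
\]
Hence $\cP(Q)\ll Q^{1+7\eta}$, and Proposition \ref{prop:amplify} gives $\Phi(Q)\ll Q^{1/2+8\eta}$. By Proposition \ref{prop:FE} and \eqref{eq:BP}, for all $N\ge1$,
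\begin{equation}\label{eq:regular}
\cB(\cG,N)\ll(NQ)^{9\eta}\big(N+(QN)^{1/2}\big).
\end{equation}

Next let $\cG$ consist of the forms with one given lift $\Pi$, so that $|\cG|\le r$. By Lemma \ref{lem:fibre} they share a parameter $t\in[T,2T]$. We may therefore regard $\cG$ as a subset of $\cF(q,1,t)$, and use all the results above with $Q_0=q^3t^3$ in place of $Q$. Choose $1\le M\le Q_0$ with $\cP(M)=M^{1/2}\Phi(Q_0)$. At $N=M$ the last term of \eqref{eq:key} is absorbed on the left, so $\cP(M)\ll Q_0^{1+7\eta}$. Also $\cP(M)/M\ll rQ_0^\eta$ by \eqref{eq:trivial}. Multiplying these two bounds gives $\Phi(Q_0)^2\ll rQ_0^{1+8\eta}$. As before, we deduce
\begin{equation}\label{eq:irregular}
\cB(\cG,N)\ll(NQ)^{9\eta}\big(N+(rq^3T^3N)^{1/2}\big).
\end{equation}

By Lemma \ref{lem:Linnik}, the irregular forms are covered by $O(Q^\eta)$ sets of this second kind. Adding \eqref{eq:regular} and \eqref{eq:irregular}, and taking $\eta$ small in terms of $\eps$, proves Theorem \ref{thm:general}. The case $q=1$, $\Delta=T$ is the upper bound in Theorem \ref{thm:main}. \qed

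\begin{proof}[Proof of Corollary \ref{coro:squares}]
M\"obius inversion gives
\[
\lambda_f(n^2)=\sum_{\substack{d^2\mid n\\(d,q)=1}}\mu(d)\lambda_{\sym^2f}(n/d^2).
\]
By duality, Cauchy's inequality and the divisor bound, the norm formed with $\lambda_f(n^2)$ is $\ll N^\eps\sum_{d\le\sqrt N}\cB(\cF,N/d^2)$. Now apply Theorem \ref{thm:general}.
\end{proof}

\section{Lower bounds}
It remains to prove the lower bound in Theorem \ref{thm:main}. Here $q=1$, $Q=T^4$ and $|\cF|\asymp T^2$. By Lemma \ref{lem:Linnik} there are $O(rQ^\eps)=o(T^2)$ irregular forms, so there are $\gg T^2$ regular ones. We show that
\begin{equation}\label{eq:lower}
\cB(\cF,N)\gg(NT)^{-O(\eta)}\big(N+T^2N^{1/2}\big),
\end{equation}
with an absolute constant in the exponent.

\subsection{The range $N\le Q^{1/\eta}$}
If $N\le4Q^{2\eta}$, the sequence supported at $n=1$ gives $\cB(\cF,N)\ge|\cF|$, which suffices.

Otherwise choose $K\in\cK$ with $\frac12N^{1/2}<K\le N^{1/2}$. As in \cite[\S6.2]{Y}, let ${\bf a}$ be the indicator function of $\{p^2:p\in\cL_K\}$. The regular forms alone then give
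\[
\cB(\cF,N)\gg T^2|\cL_K|\gg\frac{T^2N^{1/2}}{\log N}.
\]
Next choose $K\in\cK$ with $N/2<K\le N$, and let $f$ be regular. By \eqref{eq:bias}, $A_f(1,p^2)\le2A_f(1,p)^2+\frac14$. Therefore
\[
\cB(\cF,N)\ge\sum_{n\le N}A_f(1,n)^2\ge\tfrac18|\cL_K|\gg\frac N{\log N}.
\]

\subsection{The range $N>Q^{1/\eta}$}
Now the term $N$ dominates in \eqref{eq:lower}. Take any $f\in\cF$ and write
\[
\sum_nA_f(1,n)^2n^{-s}=L(s,\pi_f\times\pi_f)\prod_pE_p(s).
\]
The series $E_p$ has no term in $p^{-s}$, so \eqref{eq:KimSarnak} gives $E_p(s)=1+O(p^{7/8-2\sigma})$ for $\sigma\ge19/20$. The product is thus holomorphic and uniformly bounded in that half-plane. The Euler factor on the left is at least $1$ at $s=1$, so $E_p(1)\ge(1-p^{-9/16})^9$. Hence $\prod_pE_p(1)\gg1$.

The residue of $L(s,\pi_f\times\pi_f)$ at $s=1$ is $\gg T^{-C}$ for an absolute constant $C$ \cite[Theorem 3]{Br}. Taking a smooth minorant of the interval $[0,N]$ and moving the contour to $\sigma=19/20$, we find, for some absolute $c,C'>0$,
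\[
\cB(\cF,N)\ge\sum_{n\le N}A_f(1,n)^2\ge cNT^{-C}-O\big(N^{19/20}T^{C'}\big).
\]
Since $T<N^\eta$, this is $\gg N^{1-C\eta}$ once $\eta$ is small. This proves \eqref{eq:lower}, and with it Theorem \ref{thm:main}. \qed

\end{document}
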